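\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,cite}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\loc}{\mathrm{loc}}

\title[Internal solitary waves in infinite depth]
{Global Continuation, Stagnation, and Trapped Cores for Internal Solitary
Waves in Infinitely Deep Stratified Fluids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider solitary waves in a continuously stratified fluid of infinite depth
above a flat bed. The steady Euler equations reduce to Long's equation
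$$
 \rho(\psi)\Delta\psi+\tfrac12\rho'(\psi)(|\nabla\psi|^2-1)
 +gc^{-2}\rho'(\psi)(y-\psi)=0,\qquad y>0 .
$$
For every smooth stable density profile whose first two derivatives are
$O(y^{-3})$, we construct a connected set of solitary waves that starts at the
long-wave speed $c_*$ and contains waves of every amplitude. The waves cannot
broaden into a front, and the horizontal velocity relative to the wave comes
arbitrarily close to zero along the branch.

Under one further condition, satisfied by the hyperbolic tangent and
exponential profiles, the speeds of these waves fill $(c_*,\infty)$. The branch
then passes through a smooth wave at the onset of overturning, and every wave of
large amplitude $a$ carries a core of closed streamlines whose area is at least
of order $a^2$. This establishes, for the full Euler equations, the
large-amplitude regime that Davis and Acrivos found numerically and
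experimentally in 1967.
\end{abstract}
\maketitle

\section{Introduction}
Let $\HH=\R\times(0,\infty)$ be filled by an incompressible inviscid fluid whose
density at rest, $\rho(y)$, decreases to $1$ as $y\to\infty$. Seen from a frame
moving with a solitary wave of speed $c>0$, the flow satisfies
\begin{equation}\label{E:euler}
 \varrho(\mathbf v\cdot\nabla)\mathbf v+\nabla p=-g\varrho e_y,\qquad
 \operatorname{div}\mathbf v=0,\qquad \mathbf v\cdot\nabla\varrho=0
 \qquad\text{in }\HH,
\end{equation}
with $\mathbf v\cdot e_y=0$ on the bed, and with $\mathbf v\to(c,0)$ and
$\varrho-\rho(y)\to0$ at infinity. Put
$$
 \mathbf v=c(\psi_y,-\psi_x),\qquad \varrho=\rho(\psi),\qquad
 \eta=y-\psi,\qquad \lambda=g/c^2 .
$$
Then \eqref{E:euler} follows from the equation of Dubreil-Jacotin and Long
\cite{DJ,Long},
\begin{equation}\label{E:long}
 \rho(\psi)\Delta\psi+\tfrac12\rho'(\psi)(|\nabla\psi|^2-1)
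 +\lambda\rho'(\psi)\eta=0,
\end{equation}
where the displacement $\eta$ vanishes on the bed and at infinity. The pressure
is $p=p_0(\psi)-g\varrho\eta+\frac12c^2\varrho(1-|\nabla\psi|^2)$, with
$p_0'=-g\rho$. Our aim is to construct solutions of arbitrary size and to
determine their speeds and streamline patterns.

The linearization at $\eta=0$ has continuous spectrum, which begins at
\begin{equation}\label{E:threshold}
 \lambda_*:=\inf_{\varphi\in C_c^\infty(0,\infty)}
 \frac{\int_0^\infty\rho\,\varphi'^2}{\int_0^\infty|\rho'|\varphi^2}.
\end{equation}
The corresponding long-wave speed is $c_*:=\sqrt{g/\lambda_*}$.

The problem goes back to Benjamin \cite{Benjamin} and to Davis and Acrivos
\cite{DA}. Their weakly nonlinear theory near $c_*$ leads to the Benjamin--Ono
equation \cite{Ono}. Davis and Acrivos also found, by computation and in
experiments, that large waves have closed streamlines and carry fluid with them.
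Tung, Chan and Kubota \cite{TCK} studied finite-amplitude solutions of Long's
equation and computed such waves over a wide range of depths. They serve as
models of the atmospheric morning glory \cite{Christie}.

Rigorous global theories are available in finite depth
\cite{Turner,BBT,Amick84,AmickTurner,CWW}. In a channel a branch of solitary
waves can broaden at bounded amplitude into a front that joins two parallel
flows \cite{AmickTurner,LambWan}. In infinite depth, waves of small amplitude
were constructed by Amick \cite{Amick94} for two layers and by Sun \cite{Sun}
for continuous stratification. For a continuously stratified fluid of infinite
depth we know of no proof that solitary waves of large amplitude exist, or that
any solitary wave has closed streamlines.

We work with symmetric, single-crested waves of elevation and prove:
\begin{enumerate}[label=(\roman*)]
\item every such wave has $c>c_*$, and broadening does not occur;
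\item a connected set issuing from $c_*$ contains waves of every amplitude, and
its non-overturning part comes arbitrarily close to horizontal stagnation.
\end{enumerate}
If in addition $\rho-1\le K|\rho'|$ for some $K$, then:
\begin{enumerate}[label=(\roman*),resume]
\item waves of large amplitude $a$ have $c^2$ comparable to $ga$, and a
recirculating core of area at least a fixed multiple of $a^2$;
\item every speed $c>c_*$ occurs on the connected set, which also contains a
smooth wave whose horizontal velocity has minimum exactly zero.
\end{enumerate}
We make no Boussinesq approximation, and the density contrast need not be small.

Two arguments carry the proof. First, a wave is monotone on each side of its
crest, so a plateau arising in a limit of waves has nonnegative second
variation. This principle is familiar from work on De Giorgi's conjecture
\cite{AC}. We show by an explicit test function that in infinite depth no
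nontrivial parallel flow has this property. The resulting compactness lets us
pass to the limit from Rabinowitz continua on bounded domains, as Amick and
Toland \cite{AmickToland} did in a strip.

Second, we rescale a large wave by its amplitude. If (iii) failed, the weight of
the lifted fluid would vanish in the limit, and the square of the limiting
complex velocity would be holomorphic. A similar use of the stress tensor is
standard in Ginzburg--Landau theory \cite{SS}. Here it forces the limit to be the
uniform stream. A comparison of lift with weight then shows that no small eddy
can have been lost in the limit, which contradicts the normalization.

Section~\ref{sec:results} contains the assumptions and theorems.
Sections~\ref{sec:prelim} and~\ref{sec:compact} prove (i).
Section~\ref{sec:large} proves (iii), Section~\ref{sec:global} proves (ii), and
Section~\ref{sec:speed} deduces (iv).

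\section{Analytical framework and main results}\label{sec:results}

\subsection{Structural assumptions on the density}
\begin{enumerate}[label=$\mathbf{(R_{\arabic*})}$]
\item\label{R1} $\rho\in C^\infty([0,\infty))$ is nonincreasing and nonconstant,
$\rho(\infty)=1$, and $|\rho'(s)|+|\rho''(s)|\le C(1+s)^{-3}$.
\item\label{R2} There is $K>0$ such that $\rho(s)-1\le K|\rho'(s)|$ for $s\ge0$.
\end{enumerate}
Condition \ref{R1} is in force throughout. Condition \ref{R2} is assumed only
where stated. It implies $\rho'(0)<0$.

\begin{remark}[Model profiles]
Both conditions hold for $1+\delta e^{-s/h}$ and for
$1+\delta(1-\tanh((s-s_1)/h))$, with any $\delta,h>0$ and $s_1\in\R$. They also
hold for a smooth profile that equals $1$ on $[h,\infty)$, has $\rho'<0$ on
$[0,h)$, and is convex near $h$.
\end{remark}

Streamlines with $\psi<0$ do not come from upstream, so their density must be
prescribed. If $\rho'(0)<0$, we put $s_0=-1$ and fix any smooth nonincreasing
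extension of $\rho$ to $\R$ that is constant on $(-\infty,s_0]$. If
$\rho'(0)=0$, we put $s_0=0$ and extend $\rho$ by the constant $\rho(0)$.
Constants may depend on this choice.

\subsection{The semilinear form and the solution set}
Following Yih \cite{Yih}, set
$$
 S(s):=\int_0^s\sqrt\rho,\qquad b:=-\rho'/\sqrt\rho\ge0,\qquad
 \Psi:=S(\psi),\qquad u:=S(y)-\Psi .
$$
Equation \eqref{E:long} is equivalent to each of
\begin{gather}
 \Delta\Psi=b(\psi)\bigl(\lambda\eta-\tfrac12\bigr),\label{E:Psi}\\
 -\Delta u=f(\lambda,y,u):=b(\psi)\bigl(\lambda\eta-\tfrac12\bigr)+\tfrac12b(y),
 \label{E:u}
\end{gather}
where $\psi=S^{-1}(S(y)-u)$ in \eqref{E:u}. The function $f$ is locally
Lipschitz, $f(\lambda,y,0)=0$, and
\begin{equation}\label{E:fbound}
 |f_u(\lambda,y,u)|\le C_A(1+y)^{-3}\qquad\text{for }|\lambda|,|u|\le A .
\end{equation}

Let $X$ be the space of continuous functions on $\overline\HH$ that vanish on
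the bed and at infinity, with the supremum norm. The map $\eta\mapsto u$ is a
bi-Lipschitz bijection of $X$ that preserves sign, and $|\eta|\le|u|$. We use
the two unknowns interchangeably. Define
$$
 \cS:=\left\{(\lambda,\eta)\in(0,\infty)\times X:
 \begin{array}{l}
 \eta\in C^2(\overline\HH)\text{ solves }\eqref{E:long},\quad
 \eta>0\text{ in }\HH,\\
 \eta\text{ is even in }x,\quad \eta_x<0\text{ for }x,y>0
 \end{array}\right\}
$$
and $\cS^*:=\cS\cup\{(\lambda_*,0)\}$. We call the elements of $\cS$
\emph{waves}.

For a wave, the set $\{\psi<s_0\}$ is bounded, and $\Psi$ is harmonic there with
constant boundary values. The set is therefore empty:
\begin{equation}\label{E:lower}
 \psi\ge s_0\ge-1 .
\end{equation}
The same holds for solutions in a bounded subdomain of $\HH$ with $\eta=0$ on
its boundary. Since $\rho$ is smooth on $[s_0,\infty)$, all these solutions are
smooth. If $s_0=0$, we read $f_u$ at $\psi=0$ as a one-sided derivative.

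By \eqref{E:fbound} and local elliptic estimates, $\nabla\eta\to0$ at infinity,
and convergence in $\cS^*$ implies uniform convergence of $\nabla\eta$. Hence
$$
 a(\eta):=\max\eta,\qquad \kappa(\eta):=\inf\psi_y\le1
$$
are continuous on $\cS^*$. The first is the amplitude. The second is the least
horizontal velocity in the frame of the wave, in units of $c$.

\begin{theorem}[Supercriticality and absence of broadening]\label{T:compact}
Every wave satisfies $\lambda<\lambda_*$, that is, $c>c_*$. For every $A>0$ the
set $\{(\lambda,\eta)\in\cS^*:a(\eta)\le A\}$ is compact in $\R\times X$.
\end{theorem}

\begin{theorem}[Large waves and trapped cores]\label{T:large}
Assume \ref{R2}. There are $a_0,C>0$ such that every wave of amplitude
$a\ge a_0$ satisfies
$$
 C^{-1}ga\le c^2<2ga,\qquad |\{\psi<0\}|\ge C^{-1}a^2 .
$$
\end{theorem}

Let $\cC$ be the connected component of $(\lambda_*,0)$ in $\cS^*$. Let
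$\cC_+\subset\cC$ be the component of the same point in
$\cS^*\cap\{\kappa>0\}$.

\begin{theorem}[Global continuum]\label{T:global}
We have $a(\cC)=[0,\infty)$ and $\kappa(\cC_+)=(0,1]$.
\end{theorem}

\begin{theorem}[Range of speeds and overturning]\label{T:speed}
Assume \ref{R2}.
\begin{enumerate}[label=(\roman*)]
\item A wave of speed $c$ exists if and only if $c>c_*$, and every such speed
occurs on $\cC$.
\item The closure of $\cC_+$ is compact. It contains a smooth wave for which
$\psi_y\ge0$ everywhere and $\psi_y=0$ at some point of $\overline\HH$.
\item Every wave of sufficiently large amplitude, or of sufficiently large
speed, has closed streamlines.
\end{enumerate}
\end{theorem}

\begin{remark}[Role of the extension]
Waves in $\overline{\cC_+}$ have $\psi\ge0$. This part of the continuum,
including the limiting wave in (ii), therefore depends only on the density of
the fluid at rest.
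\end{remark}

\section{Spectral and comparison preliminaries}\label{sec:prelim}

\subsection{The threshold mode}
Let $\mathcal H$ be the Hilbert space of functions on $[0,\infty)$ with
$\varphi(0)=0$ and $\varphi'\in L^2$. Then $C_c^\infty(0,\infty)$ is dense in
$\mathcal H$, and $\varphi(y)^2\le y\|\varphi'\|_2^2$. Put
$q_\lambda(y):=f_u(\lambda,y,0)=(\lambda b+b'/2)/\sqrt\rho$. Since
$(\sqrt\rho)'=-b/2$, integration by parts gives, for
$\zeta=\sqrt\rho\,\varphi$ with $\varphi\in C_c^\infty(0,\infty)$,
\begin{equation}\label{E:form}
 \int_0^\infty(\zeta'^2-q_\lambda\zeta^2)
 =\int_0^\infty(\rho\varphi'^2-\lambda|\rho'|\varphi^2).
\end{equation}

\begin{lemma}\label{L:mode}
We have $0<\lambda_*<\infty$. There is a bounded function $\phi$, positive on
$(0,\infty)$, such that
$$
 (\rho\phi')'=\lambda_*\rho'\phi,\qquad \phi(0)=0,\qquad
 0\le\phi'(s)\le C(1+s)^{-2}.
$$
If $0\le\lambda<\lambda_*$, there is $\delta_\lambda>0$ such that
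\begin{equation}\label{E:hardy}
 \int_0^\infty(\zeta'^2-q_\lambda\zeta^2)\ge
 \delta_\lambda\int_0^\infty\frac{\zeta^2}{y^2},\qquad\zeta\in\mathcal H .
\end{equation}
\end{lemma}

\begin{proof}
Since $s\rho'(s)$ is integrable, dominated convergence shows that the
denominator in \eqref{E:threshold} is weakly sequentially continuous on
$\mathcal H$. The infimum is therefore positive and is attained at some
$\phi\ge0$ in $\mathcal H$. The Euler--Lagrange equation is
$$
 \rho(s)\phi'(s)=\lambda_*\int_s^\infty|\rho'|\phi .
$$
Thus $\phi'\ge0$ and $\phi'(0)>0$. The bound $\phi\le C\sqrt s$ gives
$\phi'=O(s^{-3/2})$. Hence $\phi$ is bounded, and then $\phi'=O(s^{-2})$.
Finally, \eqref{E:form} is at least $(1-\lambda/\lambda_*)\int\varphi'^2$, so
Hardy's inequality and density give \eqref{E:hardy}.
\end{proof}

\subsection{A barrier at large heights}
\begin{lemma}\label{L:barrier}
Let $Y,M>0$. Suppose that $v$ is bounded and continuous on $\{y\ge Y\}$ and that
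$-\Delta v\le My^{-3}$ in distributions. If $P_Yv$ is the Poisson integral of
$v(\cdot,Y)$, then $v\le P_Yv+M/(2Y)$ on $\{y\ge Y\}$.
\end{lemma}

\begin{proof}
The function $v-P_Yv-\frac M2(Y^{-1}-y^{-1})$ is bounded and subharmonic in a
half-plane and vanishes on its boundary. Hence it is nonpositive.
\end{proof}

\subsection{Supercritical speed}
We test the vertical momentum equation against the threshold mode. Related
identities in finite depth appear in \cite{Wheeler,CWW}.

\begin{proposition}\label{P:super}
Every wave satisfies $\lambda<\lambda_*$.
\end{proposition}

\begin{proof}
Suppose $\lambda\ge\lambda_*$. Choose $x_0>0$ such that $\psi_y\ge\frac12$ for
$x\ge x_0$. In that part of $\HH$ we have $\psi>0$ and $\psi_x>0$. With $\rho$
and $\phi$ evaluated at $\psi$, put
$$
 \mathbf T:=\Bigl(\rho\psi_x\psi_y,\ \tfrac12\rho(\psi_y^2-\psi_x^2-1)\Bigr),
 \qquad \mathbf J=(J_1,J_2):=\phi\,\mathbf T+\rho\phi'\eta\,e_y .
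$$
Multiplying \eqref{E:long} by $\psi_y$ gives
$\operatorname{div}\mathbf T=-\lambda\rho'\psi_y\eta$. Therefore
$$
 \operatorname{div}\mathbf J
 =\tfrac12\rho\phi'\bigl[\psi_y\psi_x^2+(\psi_y-1)^2(\psi_y+2)\bigr]
 +(\lambda-\lambda_*)|\rho'|\phi\,\psi_y\eta\ge0 .
$$
On the bed $J_2=0$. Interior gradient estimates for $u$ on discs of radius $Y/2$
give $\sup_x|\nabla\eta(x,Y)|=o(1/Y)$. Hence $\sup_x|J_2(x,Y)|=o(1/Y)$ as
$Y\to\infty$.

Let $m_Y(x):=\int_0^YJ_1(x,y)\,dy$, and note that $J_1>0$. The divergence theorem
on $(x_0,x)\times(0,Y)$ gives
$$
 m_Y(x)\ge m_Y(x_0)-o(1)\ge\tfrac12m_1(x_0)>0\qquad(x_0\le x\le Y)
$$
for large $Y$. On the other hand $J_1\le-C\eta_x$, so
$$
 \int_{Y/2}^Ym_Y(x)\,dx\le C\int_0^Y\eta(Y/2,y)\,dy=o(Y).
$$
The two estimates are incompatible.
\end{proof}

\section{Uniform localization and compactness at bounded amplitude}
\label{sec:compact}

\subsection{Exclusion of plateaus}
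\begin{lemma}[Second variation of parallel flows]\label{L:plateau}
Let $\lambda\ge0$. Let $u=u(y)\ge0$ be a bounded solution of \eqref{E:u} with
$u(0)=0$ that satisfies \eqref{E:lower}. If
\begin{equation}\label{E:stable}
 Q(\zeta):=\int_0^\infty\bigl(\zeta'^2-f_u(\lambda,y,u)\zeta^2\bigr)\ge0
 \qquad\text{for all }\zeta\in C_c^\infty(0,\infty),
\end{equation}
then $u\equiv0$ and $\lambda\le\lambda_*$.
\end{lemma}

\begin{proof}
By \eqref{E:fbound} and density, \eqref{E:stable} holds on $\mathcal H$. Since
$u$ is bounded and $u''=O(y^{-3})$, we have $u'=O(y^{-2})$, and hence
$\eta'=1-\psi'=O(y^{-2})$. Put
$$
 T:=\tfrac12\rho(\psi)(1-\psi'^2).
$$
Then $T(\infty)=0$, and \eqref{E:long} gives $T'=\lambda\rho'(\psi)\psi'\eta$.
Let $y_0\ge0$ be the least number such that $\psi'>0$ on $(y_0,\infty)$. On this
interval $T'\le0$. Thus $T\ge0$ and $\eta'\ge0$ there.

Define $\zeta:=\Psi'\eta$ for $y\ge y_0$ and $\zeta:=0$ for $y<y_0$. Either
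$\psi'(y_0)=0$, or $y_0=0$ and $\eta(y_0)=0$. In both cases
$\zeta\in\mathcal H$. Differentiating \eqref{E:Psi} gives
$-\Psi'''-f_u\Psi'=-\lambda b(\psi)$. Also
$-\lambda b(\psi)\Psi'\eta^2=T'\eta$. Two integrations by parts now yield
\begin{align*}
 Q(\zeta)&=\int_{y_0}^\infty\bigl(\rho(\psi)\psi'^2\eta'^2+T'\eta\bigr)\\
 &=-\frac12\int_{y_0}^\infty\rho(\psi)(1+2\psi')\,\eta'^3-T(y_0)\eta(y_0).
\end{align*}
Both terms are nonpositive, so \eqref{E:stable} forces $\eta'=0$ on
$(y_0,\infty)$. Then $\psi'(y_0)=1$, whence $y_0=0$ and $\eta\equiv0$. Now
\eqref{E:form} and \eqref{E:stable} give $\lambda\le\lambda_*$.
\end{proof}

\subsection{Compactness}
Fix a smooth bounded convex domain $\Omega_1\subset\HH$, symmetric in $x$, whose
boundary contains a segment of the bed centered at the origin. Put
$\Omega_L:=L\Omega_1$. Let $\cS_L$ be the set of pairs $(\lambda,u)$ such that
$\lambda>0$ and $u$ is a positive solution of \eqref{E:u} in $\Omega_L$ that
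vanishes on $\partial\Omega_L$. We extend $u$ by zero, so that $u\in X$. Since
$f$ is locally Lipschitz and independent of $x$, the moving plane theorem
\cite{GNN,BN} shows that $u$ is even in $x$ and that $u_x<0$ in
$\Omega_L\cap\{x>0\}$. We also write $\Omega_\infty=\HH$ and $\cS_\infty=\cS$.

For $\lambda=0$, equation \eqref{E:long} reads
\begin{equation}\label{E:zero}
 \rho\Delta\eta+\rho'\bigl(e_y-\tfrac12\nabla\eta\bigr)\cdot\nabla\eta=0 .
\end{equation}
By the maximum principle it has no nonzero solution that vanishes on
$\partial\Omega_L$ and at infinity, for any $L\le\infty$.

\begin{proposition}\label{P:compact}
Let $L_n\in(0,\infty]$ tend to $\infty$, and let $(\lambda_n,u_n)\in\cS_{L_n}$
be bounded in $\R\times X$. Then a subsequence converges in $\R\times X$ to a
point of $\cS^*$.
\end{proposition}

\begin{proof}
After extraction, $\lambda_n\to\lambda\ge0$ and $u_n\to u$ in
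$C^2_\loc(\overline\HH)$. The limit is a bounded nonnegative solution of
\eqref{E:u}. It is even in $x$ and nonincreasing in $|x|$.

\smallskip\noindent\emph{Step 1: decay in $x$.}
The function $-\partial_xu_n$ is a positive solution of the linearized equation
in $\Omega_{L_n}\cap\{x>0\}$. Testing that equation with
$\zeta^2/(-\partial_xu_n)$ and letting $n\to\infty$ gives
$$
 \iint\bigl(|\nabla\zeta|^2-f_u(\lambda,y,u)\zeta^2\bigr)\ge0,
 \qquad\zeta\in C_c^\infty(\{x,y>0\}).
$$
The limit $u_\infty(y):=\lim_{x\to\infty}u(x,y)$ solves \eqref{E:u}.
Translating $\zeta$ to the right gives the same inequality for $u_\infty$, for
all $\zeta\in C_c^\infty(\HH)$. Taking $\zeta=\chi(x/R)\zeta_1(y)$ and letting
$R\to\infty$ gives \eqref{E:stable}. By Lemma~\ref{L:plateau}, $u_\infty=0$ and
$\lambda\le\lambda_*$. Since $u_n(x,y)\le u_n(R,y)$ for $|x|\ge R$, we obtain
\begin{equation}\label{E:tail}
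 \lim_{R\to\infty}\limsup_{n\to\infty}\sup_{|x|\ge R,\ y\le Y}u_n=0
 \qquad\text{for every }Y>0 .
\end{equation}

\noindent\emph{Step 2: decay in $y$.}
The extended functions satisfy $-\Delta u_n\le My^{-3}$ in $\HH$, with $M$
independent of $n$. By Lemma~\ref{L:barrier}, $u_n\le P_Yu_n+M/(2Y)$ for
$y\ge Y$. By \eqref{E:tail}, the functions $P_Yu_n$ tend to zero at infinity
uniformly in $n$. As $Y$ is arbitrary, so do the $u_n$. Thus $u_n\to u$ in $X$.

\smallskip\noindent\emph{Step 3: identification of the limit.}
If $u\ne0$, then $\lambda>0$ by \eqref{E:zero}. The strong maximum principle,
applied to $u$ and to $u_x$, then gives $(\lambda,u)\in\cS$.

Suppose that $u=0$ and $\lambda<\lambda_*$. Write $-\Delta u_n=W_nu_n$. By
\eqref{E:fbound} and uniform convergence,
$|W_n-q_\lambda|\le\frac12\delta_\lambda y^{-2}$ for large $n$. Fix such an $n$.
Let $\chi_R$ be a cutoff that equals $1$ on $B_R$, vanishes outside $B_{2R}$, and
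has $|\nabla\chi_R|\le2/R$. Testing with $\chi_R^2u_n$ and using
\eqref{E:hardy} gives
$$
 \frac{\delta_\lambda}2\iint\frac{\chi_R^2u_n^2}{y^2}
 \le\iint u_n^2|\nabla\chi_R|^2\le C\sup_{\HH\setminus B_R}u_n^2
 \longrightarrow0\qquad(R\to\infty).
$$
Hence $u_n=0$, which is false. So $u=0$ implies $\lambda=\lambda_*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:compact}]
Combine Proposition~\ref{P:super} with Proposition~\ref{P:compact} for
$L_n=\infty$.
\end{proof}

\section{The large-amplitude limit}\label{sec:large}

\subsection{Elementary bounds}
By \ref{R1}, $S(s)-s$ is bounded on $[-1,\infty)$. Thus $\Psi-\psi$ and
$u-\eta$ are bounded uniformly on $\cS$.

\begin{lemma}\label{L:dip}
Let $(\lambda,\eta)$ be a wave of amplitude $a$.
\begin{enumerate}[label=(\roman*)]
\item If $a>\int_0^\infty(\sqrt\rho-1)$, then $\lambda a>\frac12$.
\item For each $\varepsilon\in(0,1)$ there is $a_\varepsilon$ such that, if
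$a\ge a_\varepsilon$, then $\psi(0,y)\le\varepsilon a$ for some $y\in[a/2,2a]$.
In particular $\kappa(\eta)\le2\varepsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $\lambda a\le\frac12$, then $\Psi-y$ is bounded and superharmonic by
\eqref{E:Psi}, and it vanishes on the bed. Hence $\Psi\ge y$, and
$\eta\le u\le S(y)-y\le\int_0^\infty(\sqrt\rho-1)$.

(ii) Suppose that $a\ge1$ and that there is no such $y$. Monotonicity in $|x|$
and the bound $\psi\ge y-a$ give $\psi\ge\varepsilon y/2$ for $y\ge a/2$. Hence
$-\Delta u\le C_\varepsilon ay^{-3}$ there. For $y\le a/2$ we have $u\le a/2+C$
by \eqref{E:lower}. Lemma~\ref{L:barrier} gives $a\le a/2+C_\varepsilon$, which
fails for large $a$. The last assertion follows from $\psi(0,0)=0$.
\end{proof}

\subsection{A rigidity lemma}
We write $z=x+iy$.

\begin{lemma}\label{L:rigid}
Let $V$ be locally Lipschitz in $\HH$, even in $x$, and nondecreasing in $|x|$,
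with $(y-1)_+\le V\le y$. Suppose that $V$ is harmonic in
$\{x\ne0,\ V>0\}\cup\{y>1\}$, and that $(V_x-iV_y)^2$ agrees almost everywhere
with a holomorphic function $\Phi$ on $\HH$. Then $V=y$.
\end{lemma}

\begin{proof}
Let $h\in[0,1]$ be the supremum of the heights of the zeros of $V$ in
$\HH\cap\{x>0\}$, with $h=0$ if there are none.

\smallskip\noindent\emph{Step 1: $V$ is harmonic in $\{y>h\}$.}
In the quadrant $\{x>0,\ y>h\}$ the function $F:=V_x-iV_y$ is holomorphic, with
$F^2=\Phi$ and $\operatorname{Re}F\ge0$. It extends continuously to the axis
$x=0$. Since $V-y$ is bounded and harmonic for $y>1$, we have $F\to-i$ as
$y\to\infty$. By evenness, $\Phi$ is real on the axis.

Suppose that $\Phi$ has a zero on the axis above height $h$. Let $iy_0$ be the
highest one, and let $k$ be its order. For $y>y_0$ we have $\Phi(iy)<0$, and so
$F(iy)=-i|F(iy)|$. Near $iy_0$ we can write $F=(z-iy_0)^{k/2}G$, with $G$
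holomorphic and nonzero. Hence
$$
 \arg F(iy_0+re^{i\vartheta})\longrightarrow
 -\frac\pi2+\frac k2\Bigl(\vartheta-\frac\pi2\Bigr)\qquad(r\to0).
$$
For $\vartheta$ slightly below $\pi/2$ this contradicts
$\operatorname{Re}F\ge0$. Thus $\Phi(iy)<0$, and $V_x(0+,y)=0$, for all $y>h$.
By reflection, $V$ is harmonic in $\{y>h\}$. It is then positive there.

\smallskip\noindent\emph{Step 2: $V=0$ on the line $y=h$.}
This is clear if $h=0$, so let $h>0$. The set $I:=\{x:V(x,h)=0\}$ is a closed
symmetric interval containing $0$. For $x\in I$, Hopf's lemma and the identity
$|\nabla V|^2=|\Phi|$ give $\Phi(x+ih)\ne0$. Thus $V|_{\{y>h\}}$ extends
harmonically to a neighborhood of $x+ih$. So $V(\cdot,h)$ is real analytic near
$I$, and either $I=\R$ or $I=\{0\}$.

If $I=\{0\}$, then $V$ vanishes on horizontal segments at heights $h_j<h$ with
$h_j\to h$. For $x>0$ the derivative
$V_x=((|\Phi|+\operatorname{Re}\Phi)/2)^{1/2}$ is continuous. Hence $\Phi$ is
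real on these segments, and by analyticity on the whole lines $y=h_j$. Since
these lines accumulate in $\HH$, $\Phi$ is constant, equal to $-1$. Then
$V_x=0$, which contradicts $I=\{0\}$.

\smallskip\noindent\emph{Step 3: conclusion.}
By Steps 1 and 2, $V=y-h$ for $y\ge h$. Hence $\Phi\equiv-1$, so $V=V(y)$ and
$|V'|=1$ almost everywhere. The function $V$ vanishes at $0$ and at $h$, and it
is affine wherever it is positive. Therefore $V=0$ on $[0,h]$, which forces
$h=0$.
\end{proof}

\subsection{Rescaling by the amplitude}
In the rest of this section we assume \ref{R2}. Let $(\lambda_n,\eta_n)$ be
waves with amplitudes $a_n\to\infty$. By Lemma~\ref{L:dip}(i) we may assume that
$\Lambda_n:=\lambda_na_n\to\Lambda\in[\frac12,\infty]$. Put
$$
 s_n(z):=\psi_n(a_nz),\qquad V_n:=\frac{S(s_n)}{a_n},\qquad
 e_n:=y-\frac{s_n}{a_n}\in[0,1],\qquad \theta:=\rho-1 .
$$
We shall derive a contradiction from each of the following hypotheses:
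\begin{enumerate}[label=(\Alph*)]
\item\label{A} $\Lambda=\infty$;
\item\label{B} $\Lambda<\infty$ and $|\{s_n<0\}|\to0$.
\end{enumerate}

We have $V_n=s_n/a_n+O(1/a_n)$ and $(y-1)_+-o(1)\le V_n\le y+o(1)$. Moreover,
\begin{equation}\label{E:Vn}
 \Delta V_n=a_nb(s_n)\bigl(\Lambda_ne_n-\tfrac12\bigr),\qquad
 |\Delta V_n|\le\nu_n:=(1+\Lambda_n)a_nb(s_n).
\end{equation}
Since $\Lambda_n\le\lambda_*a_n$, condition \ref{R1} gives
\begin{equation}\label{E:far}
 \nu_n\le Ca_n^{-1/4}\qquad\text{where }s_n\ge a_n^{3/4}.
\end{equation}
At all other points $|e_n-y|\le a_n^{-1/4}$. Hence, locally uniformly in $\HH$,
\begin{equation}\label{E:sign}
 \Delta V_n=(w(y)+o(1))\nu_n+o(1),\qquad
 w(y):=\begin{cases}(\Lambda y-\frac12)/(1+\Lambda),&\Lambda<\infty,\\
 y,&\Lambda=\infty.\end{cases}
\end{equation}

Let $\ell:=\{w=0\}\cap\HH$, which is a horizontal line or is empty. Testing
\eqref{E:sign} with cutoff functions shows that
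\begin{equation}\label{E:mass}
 \nu_n\text{ is bounded in }L^1_\loc(\HH\setminus\ell).
\end{equation}
So $V_n$ is precompact in $W^{1,1}_\loc(\HH\setminus\ell)$. After extraction,
$V_n\to V$ and $\nabla V_n\to\nabla V$ almost everywhere.

The product $V_n\Delta V_n$ is bounded in $L^1_\loc(\HH)$. This follows from
\eqref{E:mass} if $\Lambda=\infty$, and from the boundedness of $S(s)b(s)$ if
$\Lambda<\infty$. Since $|\nabla V_n|^2=\frac12\Delta V_n^2-V_n\Delta V_n$, the
sequence $V_n$ is bounded in $H^1_\loc(\HH)$.

\begin{lemma}[Vanishing weight]\label{L:weight}
Under \ref{A} or \ref{B}, $(1+\Lambda_n)\theta(s_n)\to0$ in $L^1_\loc(\HH)$.
\end{lemma}

\begin{proof}
On $\{s_n\ge0\}$, condition \ref{R2} gives
$(1+\Lambda_n)\theta(s_n)\le C\nu_n/a_n$, which tends to zero in
$L^1_\loc(\HH\setminus\ell)$. Under \ref{B} the functions
$(1+\Lambda_n)\theta(s_n)$ are uniformly bounded, and the lemma follows.

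Assume \ref{A}, so that $\ell=\emptyset$. We must show that
$\Lambda_n|\{s_n<0\}\cap R|\to0$ for each compact square $R\subset\HH$. After
extraction, $\nu_n$ converges weakly to a Radon measure $\nu$, and
$\Delta V=y\nu$ by \eqref{E:sign}. Since $V$ is locally bounded, $\nu$ has no
atoms.

Choose $\sigma>0$ such that $b>0$ on $[0,\sigma]$. Let $\gamma$ be smooth and
nonincreasing, with $\gamma=1$ on $(-\infty,0]$ and $\gamma=0$ on
$[\sigma,\infty)$. Then $|\gamma'|\le Cb$. Put $\Theta_n:=\gamma(s_n)$. Since
$\nabla s_n=a_n\nabla V_n/\sqrt{\rho(s_n)}$, Young's inequality gives
$$
 \sqrt{\Lambda_n}\,|\nabla\Theta_n|\le C\nu_n-\nabla\Theta_n\cdot\nabla V_n .
$$
For $0\le\chi\in C_c^\infty(\HH)$,
$$
 -\iint\chi\nabla\Theta_n\cdot\nabla V_n
 =\iint\chi\Theta_n\Delta V_n-\frac1{a_n}\iint\Gamma(s_n)\Delta\chi,
 \qquad \Gamma(s):=\int_0^s\gamma\sqrt\rho .
$$
The function $\Gamma$ is bounded on $[-1,\infty)$. Hence every closed square
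$R'\subset R$ satisfies
\begin{equation}\label{E:BV}
 \limsup_{n\to\infty}\sqrt{\Lambda_n}\iint_{R'}|\nabla\Theta_n|\le C\nu(R').
\end{equation}

In particular $\nabla\Theta_n\to0$ in $L^1_\loc(\HH)$. For large $n$ we have
$\Theta_n=0$ on $\{y\ge2\}$, so $\Theta_n\to0$ in $L^1_\loc(\HH)$. Since
$\Theta_n=1$ on $\{s_n<0\}$, the Sobolev--Poincar\'e inequality on $R'$ and
\eqref{E:BV} give
$$
 \limsup_{n\to\infty}\Lambda_n|\{s_n<0\}\cap R'|\le C\nu(R')^2,
$$
with $C$ independent of $R'$. Sum this over a grid of squares that fill $R$. The
total is at most $C\nu(R)\max\nu(R')$. It tends to zero with the mesh, because
$\nu$ has no atoms.
\end{proof}

\begin{lemma}[Identification of the limit]\label{L:limit}
Under \ref{A} or \ref{B}, $V=y$. Moreover,
\begin{equation}\label{E:liminf}
 \liminf_{n\to\infty}V_n(z_n)\ge V(z_0)\qquad
 \text{whenever }z_n\to z_0\in\HH\cap\{x\ne0\}.
\end{equation}
\end{lemma}

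\begin{proof}
Equation \eqref{E:Vn} implies the momentum balance
\begin{equation}\label{E:momentum}
 \Delta V_n\,\nabla V_n=-\nabla\Pi_n+\Lambda_n\theta(s_n)e_y,\qquad
 \Pi_n:=\bigl(\Lambda_ny-\tfrac12\bigr)\theta(s_n)
 -\lambda_n\int_{s_n}^\infty t|\rho'(t)|\,dt .
\end{equation}
For every $T\ge1$ the last integral is at most $T\theta(s_n)+C/T$ in absolute
value. So $\Pi_n\to0$ in $L^1_\loc(\HH)$ by Lemma~\ref{L:weight}. With
$\Phi_n:=(\partial_xV_n-i\partial_yV_n)^2$, equation \eqref{E:momentum} becomes
$$
 \bar\partial\Phi_n=-2\partial\Pi_n-i\Lambda_n\theta(s_n).
$$

Let $\chi\in C_c^\infty(\HH)$ equal $1$ on a disc $D$. Let $\mathsf C$ be the
Cauchy transform, so that $\bar\partial\mathsf C=I$, and put
$$
 E_n:=2\partial\mathsf C(\chi\Pi_n)+i\,\mathsf C(\chi\Lambda_n\theta(s_n)).
$$
Then $\Phi_n+E_n$ is holomorphic in $D$, and $E_n\to0$ in distributions. Also
$E_n\to0$ in measure on $D$, because the singular integral $\partial\mathsf C$
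is of weak type $(1,1)$ \cite[Chapter~II]{Stein}. Since $\Phi_n$ is bounded in
$L^1(D)$, the mean value property shows that the functions $\Phi_n+E_n$ form a
normal family. Therefore the almost everywhere limit $(V_x-iV_y)^2$ of $\Phi_n$
is holomorphic. In particular $V$ is locally Lipschitz.

To prove \eqref{E:liminf}, let $z_0=(x_0,y_0)$ and $0<x_1<x_2<x_0$. By
monotonicity, for large $n$ the value $V_n(z_n)$ is at least the mean of
$V_n(\cdot,y_n)$ over $(x_1,x_2)$. As functions of $y$, these means are bounded
in $H^1_\loc$, so they converge locally uniformly. Letting $n\to\infty$ and then
$x_1\to x_0$ gives \eqref{E:liminf}.

By \eqref{E:liminf} and \eqref{E:far}, $\Delta V_n\to0$ locally uniformly in
$\{x\ne0,\ V>0\}\cup\{y>1\}$. Lemma~\ref{L:rigid} now gives $V=y$.
\end{proof}

\subsection{Exclusion of concentrating eddies}
\begin{proposition}\label{P:eddy}
Neither \ref{A} nor \ref{B} can hold.
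\end{proposition}

\begin{proof}
Suppose that one of them holds. Then $V_n-y$ tends to zero in $L^2_\loc$ and is
bounded in $H^1_\loc$. Hence $\int_{1/4}^{1/2}|V_n(0,y)-y|^2\,dy\to0$. So for
large $n$ there is $t_n\in(\frac14,\frac12)$ with $V_n(0,t_n)>\frac15$. By
monotonicity, $V_n>\frac15$ on the whole line $y=t_n$. Choose a regular value
$\varepsilon_n\in(\frac17,\frac16)$ of $V_n$, and put
$$
 D_n:=\{y>t_n,\ V_n<\varepsilon_n\}.
$$
This set has smooth boundary, on which $V_n=\varepsilon_n$. By \eqref{E:liminf}
and monotonicity,
$$
 D_n\subset(-\delta_n,\delta_n)\times(\tfrac14,2)\qquad\text{with }\delta_n\to0 .
$$
By Lemma~\ref{L:dip}(ii) with $\varepsilon=\frac19$, the set $D_n$ contains a
point where $V_n\le\frac18$.

\smallskip\noindent\textbf{Case \ref{B}.}
Here $\Delta V_n<Ma_n(1+a_n|V_n|)^{-3}$ for some $M$ independent of $n$. For
$\tau\in\R$ let $v_\tau(x)$ solve
$$
 v_\tau''=Ma_n(1+a_n|v_\tau|)^{-3},\qquad v_\tau(0)=\tau,\quad v_\tau'(0)=0 .
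$$
The first integral gives $v_\tau'^2\le2M$, so
$\tau\le v_\tau\le\tau+\sqrt{2M}\,|x|$. Take the largest $\tau$ such that
$v_\tau\le V_n$ on $\overline{D_n}$. The two functions then touch. The strict
differential inequality excludes interior contact, so they touch on
$\partial D_n$. Thus $V_n\ge\tau\ge\frac17-\sqrt{2M}\,\delta_n$ in $D_n$, which
is false for large $n$.

\smallskip\noindent\textbf{Case \ref{A}.}
Put $\omega_n:=\Delta V_n$ and $R:=(-1,1)\times(\frac18,3)$. By \eqref{E:sign},
$\omega_n^-\to0$ locally uniformly. Since $\Delta V=0$, it follows that
$\omega_n\to0$ in $L^1(R)$. For large $n$ we have $e_n\ge\frac1{13}$ on $D_n$,
and hence $\omega_n\ge\nu_n/14\ge0$ there. The circulation
$$
 m_n:=\iint_{D_n}\omega_n=\int_{\partial D_n}|\nabla V_n|
$$
is positive and tends to zero. We estimate the lift
$\mathcal L_n:=\iint_{D_n}\omega_n\,\partial_yV_n$ in two ways.

Let $N$ denote convolution with $\frac1{2\pi}\log|z|$, and write
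$$
 V_n=N[\omega_n\mathbf 1_{D_n}]
 +N[\omega_n^+\mathbf 1_{R\cap\{y<t_n\}}]+h_n\qquad\text{in }R .
$$
By \eqref{E:far} and the bound on $\omega_n^-$, we have $\Delta h_n\to0$ in
$L^\infty(R)$. Also $h_n\to y$ in $L^1(R)$. Hence $\partial_yh_n\to1$ uniformly
on $[-\frac12,\frac12]\times[\frac14,2]$. The first potential contributes
nothing to $\mathcal L_n$, because the gradient of its kernel is odd. The second
is nondecreasing in $y$ on $\{y>t_n\}$. Therefore
\begin{equation}\label{E:lift}
 \mathcal L_n\ge(1-o(1))m_n .
\end{equation}

On $\partial D_n$ the function $s_n$ equals a constant $\bar s_n$, so
$\Pi_n-\Lambda_n\theta(\bar s_n)y$ is constant there. By \eqref{E:momentum},
$$
 \mathcal L_n=\Lambda_n\iint_{D_n}\bigl(\theta(s_n)-\theta(\bar s_n)\bigr)
 =\Lambda_n\int_{-1}^{\bar s_n}|\rho'(s)|\,A_n(s)\,ds,
$$
where $A_n(s):=|D_n\cap\{s_n<s\}|$. We bound this integral by the level-set
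argument used by Lions \cite{Lions}. For a regular value $s<\bar s_n$, put
$\Sigma_s:=D_n\cap\{s_n=s\}$. Since $\omega_n\ge0$ in $D_n$, we have
$\int_{\Sigma_s}|\nabla V_n|\le m_n$. The isoperimetric and Cauchy--Schwarz
inequalities give
$$
 4\pi A_n(s)\le|\Sigma_s|^2\le m_n\int_{\Sigma_s}|\nabla V_n|^{-1}.
$$
Multiply by $|\rho'(s)|$, integrate in $s$, and use the coarea formula. This
yields
$$
 \mathcal L_n\le\frac{m_n}{4\pi}\iint_{D_n}\Lambda_na_nb(s_n)
 \le\frac{m_n}{4\pi}\iint_{D_n}\nu_n\le\frac{14}{4\pi}\,m_n^2 .
$$
Since $0<m_n\to0$, this contradicts \eqref{E:lift}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:large}]
Recall that $\lambda a=ga/c^2$. Lemma~\ref{L:dip}(i) gives $c^2<2ga$ for large
$a$. If $\lambda a$ were unbounded on $\cS$, then, since $\lambda<\lambda_*$,
there would be a sequence satisfying \ref{A}. So $\lambda a\le C$. If the area
bound failed for every choice of $a_0$ and $C$, there would be a sequence
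satisfying \ref{B}.
\end{proof}

\begin{remark}[The Boussinesq model]
The Boussinesq form of the problem is $-\Delta\eta=\lambda|\rho'(y-\eta)|\eta$.
All four theorems hold for it, with $c^2\le Cga$ in place of $c^2<2ga$. In the
definitions and proofs one takes $S(s)=s$ and $b=-\rho'$, replaces the inertial
factor $\rho$ by $1$, and deletes the terms arising from
$\frac12\rho'(|\nabla\psi|^2-1)$. In the present section one uses $\Lambda_n$ in
place of $1+\Lambda_n$, so that $w(y)=y$. Lemma~\ref{L:dip}(i) is not used.
Instead, the case $\Lambda=0$ is excluded together with \ref{B}, since
$\Lambda_n\theta(s_n)$ and $\Pi_n$ then tend to zero locally uniformly.
\end{remark}

\section{Global continuation from the long-wave speed}\label{sec:global}
We use two classical results.

\smallskip\noindent\textbf{Rabinowitz's theorem} \cite[Theorem~1.3]{Rabinowitz}.
Consider $u=\lambda\mathsf Ku+H(\lambda,u)$ in a Banach space. Suppose that
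$\mathsf K$ is linear and compact, that $H$ is continuous and compact, and that
$H=o(\|u\|)$ at $u=0$, locally uniformly in $\lambda$. Let $\mu$ be a
characteristic value of $\mathsf K$ of odd multiplicity. Then the component of
$(\mu,0)$ in the closure of the nontrivial solutions is unbounded, or it contains
$(\mu',0)$ for another characteristic value $\mu'$.

\smallskip\noindent\textbf{Whyburn's lemma} \cite[Chapter~I, (9.3)]{Whyburn}.
If no connected subset of a compact metric space meets both of two disjoint
closed sets, then some open and closed subset contains the first and misses the
second.

\begin{lemma}[Continua on bounded domains]\label{L:bounded}
For large $L<\infty$ there is $\lambda_L$ such that
$\cS_L\cup\{(\lambda_L,0)\}$ has an unbounded connected subset containing
$(\lambda_L,0)$. Moreover, $\lambda_L\to\lambda_*$ as $L\to\infty$.
\end{lemma}

\begin{proof}
Replace $f$ by its odd extension from $u\ge0$, and work in the space of
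functions in $C^1(\overline{\Omega_L})$ that vanish on the boundary. By
\eqref{E:form}, the Dirichlet operator $-\Delta-q_0$ is positive definite. The
problem has Rabinowitz's form with
$\mathsf Ku=(-\Delta-q_0)^{-1}(bu/\sqrt\rho)$. The least characteristic value is
$$
 \lambda_L=\inf_{\varphi\in C_c^\infty(\Omega_L)}
 \frac{\iint\rho|\nabla\varphi|^2}{\iint|\rho'|\varphi^2},
$$
which is finite for large $L$. It is simple, and it is the only characteristic
value with an eigenfunction of one sign. Clearly $\lambda_L\ge\lambda_*$, and
test functions $\chi(x/R)\varphi_1(y)$ show that $\lambda_L\to\lambda_*$.

Nontrivial solutions near $(\lambda_L,0)$ have one sign. By the strong maximum
principle and Hopf's lemma, the positive solutions form an open and closed
subset of the nontrivial solutions. The only trivial solution at which they can
accumulate is $(\lambda_L,0)$. The same holds for negative solutions. So the
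component in Rabinowitz's theorem consists of $(\lambda_L,0)$ and solutions of
one sign, and it is unbounded. By oddness, its positive half together with
$(\lambda_L,0)$ is connected and unbounded.

This set lies in $\{\lambda>0\}$ by \eqref{E:zero}. By elliptic estimates it is
also unbounded in $\R\times X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:global}]
Suppose that $\cC$ lies in an open ball $B$ of $\R\times X$. The set
$\cS^*\cap\overline B$ is compact by Theorem~\ref{T:compact}. By Whyburn's lemma
it has an open and closed subset that contains $(\lambda_*,0)$ and misses
$\partial B$. A sufficiently small open neighborhood $\mathcal O$ of that subset
is bounded and satisfies $\partial\mathcal O\cap\cS^*=\emptyset$.

By Lemma~\ref{L:bounded}, $\cS_L$ meets $\partial\mathcal O$ for all large $L$.
Proposition~\ref{P:compact} then produces a point of
$\cS^*\cap\partial\mathcal O$, a contradiction. Thus $\cC$ is unbounded. Since
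$0<\lambda\le\lambda_*$ on $\cC$, connectedness gives $a(\cC)=[0,\infty)$.

Let $0<\delta<1$. By Lemma~\ref{L:dip}(ii) and Theorem~\ref{T:compact}, the set
$\mathcal K_\delta:=\cC\cap\{\kappa\ge\delta\}$ is compact. Suppose that no
connected subset of $\mathcal K_\delta$ joins $(\lambda_*,0)$ to
$\{\kappa=\delta\}$. Whyburn's lemma then gives a nonempty open and closed subset
of $\mathcal K_\delta$ on which $\kappa>\delta$. That subset is compact and open
in $\cC$, which is impossible because $\cC$ is connected and unbounded. Hence
$\delta\in\kappa(\cC_+)$.
\end{proof}

\section{Prescribed speed and overturning as consequences of the continuum}
\label{sec:speed}

\begin{proof}[Proof of Theorem~\ref{T:speed}]
(i) The amplitude is unbounded on $\cC$, while $\lambda a\le C$ for large $a$ by
Theorem~\ref{T:large}. Hence $\inf_\cC\lambda=0$. The projection of $\cC$ to the
$\lambda$-axis is an interval containing $\lambda_*$, so every $c>c_*$ is the
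speed of a wave in $\cC$. Theorem~\ref{T:compact} excludes all other speeds.

(ii) If $\kappa\ge0$, then $\psi\ge0$, and so $a<a_0$ by Theorem~\ref{T:large}.
Thus $\overline{\cC_+}$ is a compact subset of $\cS^*$. By
Theorem~\ref{T:global} it contains a point with $\kappa=0$. This point is a wave,
because $\kappa=1$ at $(\lambda_*,0)$. Since $\psi_y\to1$ at infinity, the
infimum defining $\kappa$ is attained.

(iii) If $a\ge a_0$, the set $\{\psi<0\}$ is nonempty and bounded. For every
regular value $s\in(\min\psi,0)$, the level set $\{\psi=s\}$ is a finite union of
closed streamlines in $\HH$. By Theorem~\ref{T:compact} the speed is bounded on
$\{a\le a_0\}$, so the conclusion also holds for all sufficiently fast waves.
\end{proof}

We have not shown that the wave of a given speed is unique, or that $\cC$ is a
curve. Nor do we locate the point in Theorem~\ref{T:speed}(ii). It is a true
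stagnation point if it lies on the bed or on the line $x=0$, and otherwise it is
a point where a streamline has a vertical tangent.

\end{document}
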